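\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\diff}[1]{{\rm Diff}({\mathbb C}^{#1},0)}
\newcommand{\ad}{{\rm ad}\,}
\newcommand{\Id}{{\rm Id}}
\newcommand{\gen}{^{\rm gen}}
\newcommand{\PP}{{\mathcal P}}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]

\begin{document}

\title[Density of orbits and topological rigidity]
{Density of orbits and topological rigidity for primitive groups of local biholomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
Shcherbakov and Nakai proved that a non-solvable group of germs of biholomorphisms of $(\C,0)$ has locally dense orbits and is topologically rigid. We extend both results to every dimension. We assume that the Zariski closure of the group is primitive and infinite dimensional, and that the linear part is not a discrete faithful representation. In one variable these conditions amount to non-solvability.

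For $n \geq 2$ we show that all orbits outside a closed set of vanishing $(2n-1)$-dimensional measure are dense near the origin, that the action is ergodic, and that every topological conjugacy with another group is holomorphic or antiholomorphic. No contracting element is required. In particular the results hold for generic pairs of germs tangent to the identity, also in the volume preserving and symplectic classes.

\section{Introduction}
This paper deals with the topological dynamics of groups of local biholomorphisms in several variables.

We write $\diff{n}$ for the group of germs of biholomorphisms of $\C^n$ fixing $0$, and $j^k\varphi$ for the $k$-jet of $\varphi$. Let $\Sigma \subset \diff{n}$ be finite and let $V$ be an open neighborhood of $0$ where its elements are defined and injective. We denote by $\PP(\Sigma,V)$ the pseudogroup generated by their restrictions to $V$. A subgroup $G$ of $\diff{n}$ is {\it topologically rigid} if every germ of homeomorphism $h$ of $(\C^n,0)$ with $hGh^{-1} \subset \diff{n}$ is holomorphic or antiholomorphic.

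The following theorem is a basic tool in the study of holomorphic foliations of codimension one.
\begin{teo}
\label{teo:nakai}
\cite{Sh1,Sh2,Nakai}
A non-solvable subgroup of $\diff{}$ is topologically rigid. Near the origin, its orbits are dense in the components of the complement of finitely many real analytic arcs.
\end{teo}

Two kinds of results are known for $n \geq 2$. Loray and Rebelo \cite{LR} and Belliart \cite{Belliart} proved minimality and rigidity for pseudogroups whose generators are close to the identity and in general position. They construct flows in the closure of the pseudogroup by renormalizing with a contracting element. This method does not apply to groups tangent to the identity, which are the heart of theorem \ref{teo:nakai}, nor to groups preserving a volume form. Without a contraction, Rebelo and Reis \cite{RR} for $n=2$, and Rib\'on \cite{Rib:rec} for any $n$, proved that a group that is not virtually solvable has recurrent orbits. The question of how to extend the density statement is left open in \cite{Rib:rec}, where it is observed that a non-solvable group can have a first integral. Rigidity can fail too: the map $(z_1,z_2) \mapsto (z_1,\overline{z}_2)$ conjugates any product of two subgroups of $\diff{}$ to another one.

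In both examples there is an invariant foliation. We exclude this through the Zariski closure. Let $G_k$ be the Zariski closure of $j^kG$ in the algebraic group of $k$-jets. Let ${\mathfrak g}(G)$ be the Lie algebra of formal vector fields vanishing at $0$ whose $k$-jet is in the Lie algebra of $G_k$ for every $k$.
\begin{itemize}
\item $G$ is {\it infinite dimensional} if ${\mathfrak g}(G)$ is.
\item $G$ is {\it primitive} if ${\mathfrak g}(G)$ is primitive, in the sense of Lie and Cartan, at the generic point. This means that it is transitive and preserves no foliation there; see definition \ref{def:gen}.
\item $G$ is {\it linearly non-discrete} if $j^1: G \to GL(n,\C)$ is not injective or its image is not discrete.
\end{itemize}
The last condition holds as soon as $G$ contains a non-trivial element tangent to the identity. For $n=1$ the three conditions together are equivalent to non-solvability.

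\begin{teo}
\label{teo:rigid}
Let $n \geq 2$ and let $G$ be a primitive, infinite dimensional and linearly non-discrete subgroup of $\diff{n}$. Then $G$ is topologically rigid.
\end{teo}

\begin{teo}
\label{teo:dense}
Let $G$ be as in theorem \ref{teo:rigid}. There is a finite set $\Sigma \subset G$ with the following property. For every small neighborhood $V$ of $0$ there are a ball $B$ centered at $0$ and a relatively closed set $E \subset B$, of Hausdorff measure ${\mathcal H}^{2n-1}(E)=0$, such that
\begin{itemize}
\item[(a)] the $\PP(\Sigma,V)$-orbit of every point of $B \setminus E$ is dense in $B$;
\item[(b)] every $\PP(\Sigma,V)$-invariant measurable set has zero or full Lebesgue measure in $B$.
\end{itemize}
\end{teo}

No arithmetic condition is imposed, and $G$ may have invariant subvarieties through the origin. If the first two hypotheses hold, they can be certified on a finite jet of finitely many elements. This gives many examples.

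\begin{cor}
\label{cor:generic}
Let $n \geq 2$. Let ${\mathcal D}$ be the group of germs tangent to the identity, or its subgroup preserving the standard volume form, or the standard symplectic form. Every finite jet of a pair in ${\mathcal D}^2$ extends to a finite jet all of whose representatives generate groups satisfying theorems \ref{teo:rigid} and \ref{teo:dense}. For some $N$ the same holds for all pairs outside a proper algebraic subset of the space of $N$-jets.
\end{cor}

An explicit instance is the area preserving group generated by $(x+y^2,y)$ and $(x,y+x^2)$.

Our approach does not construct flows. We use a Lie polynomial $w$ that detects the primitive infinite dimensional algebras, in the spirit of Razmyslov's work on identities of Lie algebras of Cartan type \cite{Raz}. We then produce tuples of iterated commutators converging to the identity, as in \cite{Ghys,LR}, and we keep a lower bound for $w$ on them at one point. As in the Solovay--Kitaev algorithm \cite{Kitaev}, such tuples make the closure of the pseudogroup transitive near that point. This forces a conjugacy to be differentiable there. Finally, the sizes of the commutators define a plurisubharmonic function. The polynomial $w$ occurs in every commutator, so a persistent degeneration of $w$ would send this function to $-\infty$. Hence the local argument applies outside a small set.

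We make no claim about imprimitive groups, or about groups whose linear part is faithful and discrete.

\section{Primitive Lie algebras}
This section contains the algebraic part of the proof. From now on $n \geq 2$. We denote by $W_n$ the Lie algebra of all formal vector fields in $n$ variables, with the Krull topology. The order of a vector field is its vanishing order at $0$. The open ball of center $y$ and radius $\rho$ is $B(y,\rho)$.

\subsection{Jets and infinitesimal generators}
We use the following standard facts; see \cite[section 2]{Rib:emb} and \cite{MR}. The truncations $G_{k+1} \to G_k$ are onto. A closed space of vector fields vanishing at $0$ that is invariant by $G$ is invariant by ${\mathfrak g}(G)$, because invariance is an algebraic condition on each jet. A germ $\varphi \in G$ tangent to the identity is the exponential of a unique formal vector field $\log \varphi$ of order at least $2$, and $\log \varphi \in {\mathfrak g}(G)$.

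Let $\Gamma$ be a group of germs tangent to the identity and let ${\mathfrak q}$ be the Lie algebra over ${\mathbb Q}$ generated by $\log \Gamma$. Malcev's theorem \cite[chapter II]{Rag}, applied to the unipotent group $j^N\Gamma$, gives
\begin{equation}
\label{equ:malcev}
\forall Z \in {\mathfrak q} \ \ \forall N \ \ \exists q \in {\mathbb Z}_{>0} \ \ \exists \gamma \in \Gamma: \quad j^N \log \gamma = q\, j^N Z .
\end{equation}

\subsection{Cartan's classification}
\begin{defi}
Let $L$ be a closed subalgebra of $W_n$ and put $L_0=\{X \in L: X(0)=0\}$. We say that $L$ is primitive if $L_0$ is a maximal subalgebra of codimension $n$. We say that $L$ is large if it is primitive and infinite dimensional.
\end{defi}

By Cartan's theorem \cite{GQS,Guillemin}, a large algebra $L$ is, in suitable formal coordinates, one of the following: $W_n$; the algebra $S_n$ or $H_n$ preserving the standard volume or symplectic form; the extension of one of these two by the Euler field; the contact algebra $K_n$. Let $S=S(L)$ be the closure of $[L,L]$, which is $W_n$, $S_n$, $H_n$ or $K_n$. It is large and topologically simple, its centralizer in $L$ is zero, and it is contained in every non-zero closed ideal of $L$. All this holds over any field isomorphic to $\C$.

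The algebra $S$ is a product $\prod_{k \geq -\mu} S^k$ of homogeneous components. The variables have weight $1$ and $\mu=1$, except for $K_n$, where $z_n$ has weight $2$ and $\mu=2$. The elements of $S^{-\mu}$ are constant vector fields.

\begin{lem}
\label{lem:cartan}
Let $L$ be large.
\begin{itemize}
\item[(1)] An open subalgebra of $L$ that is not contained in $L_0$ contains $S$.
\item[(2)] No non-zero vector is killed by all the matrices $DX(0)$, $X \in S_0$. An $\R$-linear map commuting with all of them is a complex scalar.
\item[(3)] Let ${\mathfrak a}$ be a closed real subalgebra with ${\mathfrak a}+i{\mathfrak a}=L$. If the values at $0$ of its elements form a space of real dimension greater than $n$, then $S \subset {\mathfrak a}$.
\end{itemize}
\end{lem}
\begin{proof}
(1) The subalgebra contains a field whose leading term $X^-$ has degree $-l<0$. The map $\ad X^-: S^{k+l} \to S^k$ is onto for every $k$. Indeed it is induced by the derivative along $X^-$ of components, potential $(n-2)$-forms, Hamiltonians or contact generating functions, and $X^-(0) \neq 0$. The subalgebra contains $S^k$ for large $k$, and we conclude by descending induction.

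(2) These matrices $A$ form a complex vector space and their images span $\C^n$. If $T$ commutes with $A$ and $iA$ then $(Ti-iT)A=0$. Hence $T$ is complex linear. For $W_n$, $S_n$ and $H_n$ the action is irreducible. For $K_n$ the matrices include ${\rm diag}(1,\hdots,1,2)$, the symplectic algebra of $\{z_n=0\}$, and a matrix sending $\partial/\partial z_n$ to a non-zero vector of that hyperplane. Both claims follow.

(3) The space ${\mathfrak a} \cap i{\mathfrak a}$ is a closed ideal of $L$, so it is enough to see that it is non-zero. Otherwise $L={\mathfrak a} \oplus i{\mathfrak a}$, and the sum is topological by linear compactness. The conjugation $\sigma$ with respect to ${\mathfrak a}$ is a continuous antilinear automorphism, and it preserves $S$. The open subalgebra $\sigma(L_0)$ does not contain $S$, so $\sigma(L_0)=L_0$ by (1). Then ${\mathfrak a}$ projects onto a real form of $L/L_0$, which has real dimension $n$. This is a contradiction.
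\end{proof}

\subsection{An identity that detects large algebras}
We need two more classical results, both surveyed in \cite{Draisma}. If $M$ is a subalgebra of codimension $r$ of a Lie algebra $L$, then there is a morphism $L \to W_r$ whose kernel is contained in $M$ \cite{GS}. The dimension of a finite dimensional primitive subalgebra of $W_n$ is bounded in terms of $n$, by the classification of Morozov and Dynkin.

\begin{pro}
\label{pro:w}
There is a multilinear Lie polynomial $w(X_1,\hdots,X_{m_0})$ with integer coefficients such that a closed subalgebra $L$ of $W_n$ is large if and only if $w(X_1,\hdots,X_{m_0})(0) \neq 0$ for some $X_i \in L$.
\end{pro}
\begin{proof}
Let $N$ be large and let $p$ be an integer of size $O(N^{1/n})$ such that, for both gradings above, there are at least $N$ monomials of weight between $1$ and $p$. With independent variables $Z$, $Y_j$, $A_{i,l}$ we put $D_i=\ad A_{i,1} \circ \hdots \circ \ad A_{i,p}$ and
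\[ v=\sum_{\sigma \in {\mathfrak S}_N} {\rm sgn}(\sigma)\, \ad (D_1Y_{\sigma(1)}) \circ \hdots \circ \ad (D_NY_{\sigma(N)}) (Z). \]

The polynomial $v$ vanishes on algebras of dimension less than $N$. It also vanishes on $W_r$ for $r<n$. Indeed, in coordinates $v$ is a sum of products of derivatives of total order $N(p+1)=O(N^{1+1/n})$. By alternation, only the products involving $N$ distinct pairs (component, multi-index) of the $Y_j$ survive. Their total order is at least $cN^{1+1/(n-1)}$ for some $c>0$. So there are none if $N$ is large.

Let us show that $v$ does not vanish on any of the four algebras $S$. Let $\chi: S \to \C[[z]]$ be the first component, or the generating function if $S=K_n$. This map is onto, graded, and equivariant for the negative part $S^-$ of $S$. Choose homogeneous $Y_j \in S$ such that the $\chi(Y_j)$ are distinct monomials of weights $1 \leq k_j \leq p$. Since $S^-$ is transitive, its enveloping algebra contains elements $D_i$ of degree $-k_i$ with $\chi(D_iY_j)(0)=\delta_{ij}$. Since $[S,S]$ is dense in $S$, each $D_i$ acts as a limit of sums of products of exactly $p$ inner derivations of $S$. So it suffices to evaluate the alternating sum with these $D_i$.

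The field $D_iY_j$ has degree $k_j-k_i-\mu$. Thus a term vanishes unless $k_{\sigma(i)}=k_i$ for all $i$, and then all the $D_iY_{\sigma(i)}$ are in $S^{-\mu}$. Take $Z=z_1^N \partial/\partial z_2$, where $z_1,z_2$ are conjugate variables if $S=H_n$. If $S=K_n$ take the field with generating function $z_n^N$. Only $\sigma=\Id$ contributes, and its contribution is a non-zero constant field.

Define $w=v(v,\hdots,v)$, with disjoint sets of variables in the inner copies. The closed span of $v(S)$ is a non-zero ideal, hence equal to $S$. So the closed span of $w(S)$ is $S$, which proves one implication.

Suppose that $L$ is not large. If $L_0$ has codimension less than $n$ then $v(L) \subset L_0$. If $L_0 \subsetneq M \subsetneq L$ for a subalgebra $M$ then $v(L) \subset M$ and $v(M) \subset L_0$. If $L$ is primitive and finite dimensional then $v(L)=0$ for $N$ large. In every case $w(L) \subset L_0$.
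\end{proof}

\begin{defi}
\label{def:gen}
Let ${\mathbb K}$ be an algebraic closure of the field of fractions of $\C[[z]]$; it is isomorphic to $\C$. Given a Lie algebra ${\mathfrak g} \subset W_n$, let ${\mathfrak g}\gen$ be the closed ${\mathbb K}$-span of the expansions $X(z+t)$, $X \in {\mathfrak g}$, regarded as formal vector fields in $t$ over ${\mathbb K}$. A group $G$ is primitive if ${\mathfrak g}(G)\gen$ is primitive.
\end{defi}

Differentiating a shortest linear relation with respect to $z$ shows that fields independent over $\C$ have expansions independent over ${\mathbb K}$. Therefore $G$ is primitive and infinite dimensional if and only if ${\mathfrak g}(G)\gen$ is large. By proposition \ref{pro:w} this happens if and only if $w$ does not vanish identically on ${\mathfrak g}(G)$.

\begin{lem}
\label{lem:normal}
Let $G$ be primitive and infinite dimensional. Let ${\mathfrak h} \neq 0$ be a $G$-invariant complex Lie algebra of formal vector fields vanishing at $0$. Then ${\mathfrak h}$ is not solvable and $w$ does not vanish identically on ${\mathfrak h}$.
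\end{lem}
\begin{proof}
We can suppose that ${\mathfrak h}$ is closed. Then it is normalized by ${\mathfrak g}={\mathfrak g}(G)$. The algebra $L=({\mathfrak g}+{\mathfrak h})\gen$ is large by proposition \ref{pro:w}. Its non-zero closed ideal ${\mathfrak h}\gen$ contains $S(L)$ and satisfies every multilinear identity of ${\mathfrak h}$.
\end{proof}

\subsection{Non-degenerate tuples}
Let $m=m_0+2n+2n^2$. Given $X=(X_1,\hdots,X_m)$ we write $w(X)=w(X_1,\hdots,X_{m_0})$. Consider the $\R$-linear map
\[ \Phi_X(T,\Lambda)=\big( \Lambda(X_i(0))-[DX_i(0),T] \big)_{1 \leq i \leq m}. \]
Here $T \in {\rm End}_\R(\C^n)/\C\,\Id$ and $\Lambda \in {\rm Hom}_\R(\C^n,{\rm End}_\R(\C^n))$. We define
\[ a(X)=|w(X)(0)|^2, \qquad b(X)=\det (\Phi_X^*\Phi_X). \]
Let $c(X)$ be the sum of the real Gram determinants of all sets of $n+1$ vectors among the $X_i(0)$, and let $\Delta=abc$. These are homogeneous polynomials in the real and imaginary parts of the Taylor coefficients. A subscript $y$ means that a polynomial is evaluated on the expansions at $y$.

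\begin{lem}
\label{lem:alg}
Suppose $a(X) \neq 0$ and let $Y \in W_n$ with $Y(0) \neq 0$.
\begin{itemize}
\item[(1)] There are Lie monomials $Z_1,\hdots,Z_m$ in $X$ and $Y$, each containing $Y$, such that $a(Z) \neq 0$.
\item[(2)] If $c(X) \neq 0$ they can be chosen with $\Delta(Z) \neq 0$.
\item[(3)] For every $M$, some Lie monomial in $X$ and $w(X)$, of length at least $M$ and containing $w(X)$, does not vanish at $0$.
\item[(4)] There are Lie monomials $Z_1,\hdots,Z_{n+2}$ in $X$ such that $Z_1,\hdots,Z_n$ are independent at $0$ and, in this basis, some coefficients $f$ of $Z_{n+1}$ and $f'$ of $Z_{n+2}$ satisfy $(df \wedge df')(0) \neq 0$.
\end{itemize}
\end{lem}
\begin{proof}
The closed algebra $L$ generated by $X$ and $Y$ is large. The closed span of the monomials containing $Y$ is a non-zero ideal, so it contains $S$. This gives (1) by multilinearity. Taking $Y=w(X)$ it gives (3), since $[S,S]$ is dense in $S$.

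For (2), the closed real algebra ${\mathfrak a}$ generated by $X$ and $Y$ satisfies ${\mathfrak a}+i{\mathfrak a}=L$ by linear compactness. It contains $S$ by lemma \ref{lem:cartan}(3). Let ${\mathfrak b}$ be its closed real ideal generated by $Y$. The closed span of $[S,{\mathfrak b}]$ lies in ${\mathfrak b}$ and is a non-zero complex ideal of $L$. Hence $S \subset {\mathfrak b}$. Choose the first $m_0$ monomials as in (1), and the others so that their $1$-jets span $j^1{\mathfrak b}$ over $\R$. Then $c(Z) \neq 0$. If $\Phi_Z(T,\Lambda)=0$ then $T$ commutes with the linear parts of $S_0$. Thus $T=0$ by lemma \ref{lem:cartan}(2), and then $\Lambda=0$.

For (4), let $L$ be generated by $X$, and choose $Z_1,\hdots,Z_n$ by transitivity. If the claim fails then, as $n \geq 2$, some $\xi \neq 0$ is killed by the differentials at $0$ of all coefficients of all elements of $L$. For $Z=\sum f_iZ_i \in L_0$ we get $DZ(0)\xi=\sum df_i(\xi)Z_i(0)=0$. This contradicts lemma \ref{lem:cartan}(2).
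\end{proof}

The next lemma makes such statements quantitative.

\begin{lem}
\label{lem:loj}
Let $p$ and $q_\lambda$ be real polynomials in the real and imaginary parts of the coefficients of finitely many formal vector fields. Suppose that $p \neq 0$ implies $q_\lambda \neq 0$ for some $\lambda$, whenever the coefficients lie in $F(i)$ for a real closed field $F \supset \R$ of the cardinality of $\R$. Then there are $e>0$ and a finite set of indices with the following property. If $\delta \leq 1/2$, the fields are holomorphic and bounded by $1/\delta$ on $B(y,\delta)$, and $|p_y| \geq \delta$, then $|(q_\lambda)_y| \geq \delta^e$ for one of these indices.

The same holds for complex polynomials in the coefficients, and then it suffices to check the hypothesis over $\C$.
\end{lem}
\begin{proof}
The polynomial $p$ lies in every real prime ideal containing the $q_\lambda$. By the real Nullstellensatz \cite[section 4.1]{BCR}, some $p^{2k}$ plus a sum of squares is a finite combination of the $q_\lambda$. Only finitely many Taylor coefficients occur in this relation, and Cauchy's estimates bound them by a power of $1/\delta$. In the complex case we use Hilbert's Nullstellensatz, which holds for countably generated $\C$-algebras.
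\end{proof}

The fields $F(i)$ are isomorphic to $\C$, and the proofs of lemmas \ref{lem:cartan} and \ref{lem:alg} remain valid with $F$ in place of $\R$. So lemma \ref{lem:loj} applies to each part of lemma \ref{lem:alg}. In part (4) we use the polynomial $|D^5\, df \wedge df'|^2(0)$, where $D=\det(Z_1,\hdots,Z_n)$. We call the result the {\it quantitative form} of lemma \ref{lem:alg}. Its exponents and its finite lists of monomials depend only on $n$, and on $M$ in part (3). Let $K_1$ bound the lengths of the monomials in the lists for (1) and (2).

\section{Density and rigidity}
In this section $C$ denotes a large constant that can grow from one line to the next.

\subsection{Commutators}
A {\it Lie word} is an expression $P$ built from letters by means of the bracket and of $w$. It determines a group word $\hat P$. We replace brackets by commutators, with the matching sign convention, and the combination of monomials $w=\sum n_jZ_j$ by $\prod \hat Z_j^{n_j}$. The letters of $w(P_1,\hdots,P_{m_0})$ are those of the $P_i$, each $P_i$ being counted once. If numbers $s_i$ are attached to the letters, $\pi(P)$ is their product over the letters of $P$, with multiplicity.

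\begin{lem}
\label{lem:word}
Given $P$ there is $C$ with the following property. Let $g_i=\Id+s_iX_i$ with $|X_i| \leq 1$ on $B(y,\rho)$, where $\rho \leq 1/2$ and $s_i \leq \varepsilon \leq \rho^C$. Then $\hat P(g)$ is defined on $B(y,\rho/2)$, and there
\[ \hat P(g)=\Id+\pi(P)(P(X)+R), \qquad |P(X)| \leq \rho^{-C}, \quad |R| \leq \varepsilon\rho^{-C}. \]
\end{lem}
\begin{proof}
We can suppose that the $k$ letters are distinct. Regard the $s_i$ as complex variables. On a polydisc of radius $\rho/C$ the map $\hat P(g)-\Id$ is holomorphic in $s$ and bounded by $\rho$. It vanishes when some $s_i$ does, and the coefficient of $s_1 \cdots s_k$ is $P(X)$. Divide by $s_1\cdots s_k$ and apply Cauchy's estimates.
\end{proof}

Let ${\mathcal W}$ be a finite set of Lie words with at least two letters. A {\it tower} is a sequence of $m$-tuples $g^j$ such that each $g_i^{j+1}$ is $\hat P(g^j)$ for some $P \in {\mathcal W}$. Given positive weights $d_i^0$, we define $d_i^{j+1}$ as the sum of the weights of the letters of $P$. We put $d_j=\min_i d_i^j$, so that $d_j \geq 2^jd_0$.

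\begin{lem}
\label{lem:tower}
Given ${\mathcal W}$ and $0<\theta \leq 1/2$ there is $C$ with the following property. Suppose $|g_i^0-\Id| \leq e^{-d_i^0}$ on $B(y,3\rho)$, with $\rho \leq 1/2$ and $d_0 \geq C\log(1/\rho)$. Then $g_i^j$ is defined on $B(y,(1+2^{1-j})\rho)$, and $|g_i^j-\Id| \leq e^{-(1-\theta)d_i^j}$ there. The plurisubharmonic functions
\[ u_j(x)=\max_i \frac{1}{d_i^j} \log \sup_{B(x,2^{-j}\rho)} |g_i^j-\Id| \]
satisfy $u_{j+1} \leq u_j+c_j$ on $B(y,\rho)$, for positive constants with $\sum c_j \leq \theta$.
\end{lem}
\begin{proof}
Apply lemma \ref{lem:word} inductively on balls of radius $2^{-j-1}\rho$. At step $j$ the product of the bounds of the letters is multiplied by at most $(2^{j+1}/\rho)^{C'}$, where $C'$ depends on ${\mathcal W}$. So we can take $c_j=C'\log(2^{j+1}/\rho)/(2^jd_0)$, both for the local and for the uniform bounds.
\end{proof}

\subsection{Frames}
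\begin{defi}
Let $\delta \leq 1/2$. A tuple $g=(g_1,\hdots,g_m)$ is an $(\varepsilon,\delta,K)$-frame at $y$, with sizes $s_i$, if
\[ g_i=\Id+s_iX_i, \quad \varepsilon^K \leq s_i \leq \varepsilon, \quad |X_i| \leq 1 \ {\rm on} \ B(y,\delta), \quad \Delta_y(X) \geq \delta . \]
It is a preframe if the last condition is replaced with $a_y(X) \geq \delta$.
\end{defi}

By Cauchy's estimates we can fix $C_0 \geq 1$ and $\kappa_0 \geq 100\,C_0$, depending only on $n$, such that a frame has the following properties at every $x \in B(y,\delta^{\kappa_0})$. The numbers $a_x(X)$, $c_x(X)$ and the least singular value of $\Phi_X$ at $x$ are at least $\delta^{C_0}$. Moreover every $\xi \in \C^n$ can be written as
\begin{equation}
\label{equ:span}
\xi=\sum \alpha_iX_i(x), \qquad \alpha_i \in \R, \quad \sum |\alpha_i| \leq \delta^{-C_0}|\xi| .
\end{equation}
This last property follows from the bound for $\Phi_X$ with $T=0$.

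The point of the next lemma is that $\varepsilon$ decreases faster than $\delta$.

\begin{lem}
\label{lem:step}
There is $\kappa>1$ such that, for every $K \geq 2K_1$, there are $C_K$ and a finite set ${\mathcal W}$ of Lie words containing $w(X)$ with the following property. Let $g$ be an $(\varepsilon,\delta,K)$-frame at $y$ with $\delta \leq 1/C_K$ and $\varepsilon \leq \delta^{C_K}$. Then for some $P_i \in {\mathcal W}$ the tuple $(\hat P_i(g))$ is an $(\varepsilon',\delta^\kappa,K)$-frame at a point $y'$, with sizes $s_i'$, where
\[ B(y',\delta^\kappa) \subset B(y,\delta^{\kappa_0}), \quad \varepsilon^{C_K} \leq \varepsilon' \leq \varepsilon^{2\kappa}, \quad \delta^{C_K} \leq s_i'/\pi(P_i) \leq \delta^{-C_K}. \]
\end{lem}
\begin{proof}
Let $M$ be an integer to be chosen. Here $C$ depends on $M$, but $\kappa_1$, $\kappa_2$ and $\kappa$ do not. The quantitative form of lemma \ref{lem:alg}(3) and lemma \ref{lem:word} give a word $P$ with at least $M$ letters such that $f=\hat P(g)$ satisfies
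\[ |f(y)-y| \geq \delta^C\pi(P), \qquad |f-\Id| \leq \delta^{-C}\pi(P) \ \ {\rm on} \ B(y,\delta/2). \]

Put $\rho=\delta^{\kappa_0+1}$. Starting at $y$, move to a point at distance less than $\rho$ where $|f-\Id|$ is more than twice as large, for as long as possible. The process stops after at most $C\log(1/\delta)$ moves, at a point $y'$ with $B(y',\rho) \subset B(y,\delta^{\kappa_0})$. Let $\beta=2|f(y')-y'|$ and $Y=(f-\Id)/\beta$. Then $|Y| \leq 1$ on $B(y',\rho)$ and $|Y(y')|=1/2$. Moreover $\delta^C \leq \beta/\pi(P) \leq \delta^{-C}$, so $\varepsilon^C \leq \beta \leq \varepsilon^{M-1}$.

The bounds for $X$ and $Y$ on $B(y',\rho)$ do not involve $M$. The quantitative form of lemma \ref{lem:alg}(2) gives monomials $Z_i$ in $X$ and $Y$ with $\Delta_{y'}(Z) \geq \delta^{\kappa_1}$. Attach the size $\beta$ to the letter $f$. By lemma \ref{lem:word},
\[ \hat Z_i(g,f)=\Id+\pi(Z_i)\big(Z_i+O(\varepsilon\delta^{-\kappa_2})\big), \]
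and this map is within $s_i'=\delta^{-\kappa_2}\pi(Z_i)$ of $\Id$ on $B(y',\rho/2)$. Since $\Delta$ is homogeneous, the fields normalized by the $s_i'$ satisfy $\Delta_{y'} \geq \delta^\kappa$ for some $\kappa \geq \kappa_0+2$.

Now choose $M>\max(K,4\kappa)+1$, and then $C_K$ large. We have $\beta \leq s_i$ for all $i$, and each $Z_i$ contains $Y$. Hence $\beta^{K_1} \leq s_i' \leq \beta^{1/2}$, and we can take $\varepsilon'=\beta^{1/2}$.
\end{proof}

For each $K \geq 2K_1$ we fix a small $\theta>0$, and then $\eta_K>0$ small enough for the next proof, in such a way that
\begin{equation}
\label{equ:small}
2C_K(2\theta K+C_0\eta_K) \leq 1/100 .
\end{equation}
An $(\varepsilon,\delta,K)$-frame is {\it good} if $\varepsilon^{\eta_K} \leq \delta \leq \eta_K$.

\begin{pro}
\label{pro:tower}
A good frame at $y$ is the base of a tower $g^j$ over the set ${\mathcal W}$ of lemma \ref{lem:step}, where $g^j$ is an $(\varepsilon_j,\delta_j,K)$-frame at a point $y_j$ with sizes $s_i^j$. There is a point $x_0$ lying in every $B(y_j,\delta_j^{\kappa_0})$. With the weights $d_i^0=\log(1/s_i^0)$ we have
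\[ \varepsilon_j^{C_K} \leq \varepsilon_{j+1} \leq \varepsilon_j^{2}, \qquad \delta_j \geq \varepsilon_j^{\eta_K}, \qquad |\log(1/s_i^j)-d_i^j| \leq \theta d_i^j, \]
and $|g_i^j-\Id| \leq (s_i^j)^{1-2\theta}$ on $B(y,\delta/3)$.
\end{pro}
\begin{proof}
Iterate lemma \ref{lem:step}. The ratio $\log \delta_j/\log \varepsilon_j$ is at most $2^{-j}\eta_K$, so its hypotheses persist. The nested balls define $x_0$. At step $j$, the numbers $\log s_i^{j+1}$ and $\log \pi(P_i)$ agree up to a relative error $C_K2^{-j}\eta_K$. These errors are summable, which gives the comparison with $d_i^j$ if $\eta_K$ is small. The last bound follows from lemma \ref{lem:tower} with $\rho=\delta/3$.
\end{proof}

\subsection{Dynamics near a good frame}
Fix $\PP=\PP(\Sigma,V)$ and a good frame at $y$ formed by elements of $\PP$. With the notation of proposition \ref{pro:tower}, put $U=B(x_0,\delta^{\kappa_0})$ and $B_1=B(x_0,\delta/8)$. We call $U$ a {\it homogeneous ball}; it contains $y$. A map $\varphi$ on $B_1$ is {\it admissible} if it is a uniform limit of elements of $\PP$ and $\|\varphi\|:=\sup_{B_1}|\varphi-\Id| \leq \delta/100$.

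\begin{pro}
\label{pro:trans}
For every $p \in U$ there is an admissible map $\varphi_p$ with $\varphi_p(p)=x_0$ and $\|\varphi_p\| \leq 3|p-x_0|^{0.99}$. The orbit of every point of $U$ is dense in $U$, and every invariant measurable set has zero or full measure in $U$.
\end{pro}
\begin{proof}
Let $t=|p-x_0|>0$ and let $j$ be the least index with $\varepsilon_j \leq t^2$. Let $\sigma_i$ be the supremum of $|g_i^j-\Id|$ on $B(y,\delta/3)$. We claim that
\[ \delta_j^{-C_0}\sigma_i/s_i^j \leq t^{-0.01}. \]
If $j=0$ this holds because $\sigma_i \leq s_i^0$ and $t<\delta^{\kappa_0}$. If $j>0$ then $\varepsilon_j>t^{2C_K}$, and the claim follows from proposition \ref{pro:tower} and (\ref{equ:small}).

Write $x_0-p=\sum \alpha_iX_i^j(x_0)$ as in (\ref{equ:span}). Round $\alpha_i/s_i^j$ towards zero to an integer $n_i$, and let $\gamma=(g_1^j)^{n_1} \circ \hdots \circ (g_m^j)^{n_m}$. We have $\sum |n_i|\sigma_i \leq t^{0.99}$. Thus $\gamma$ is defined on $B(x_0,\delta/4)$ and moves points by at most $t^{0.99}$. Along the trajectory of $p$, each factor $(g_i^j)^{\pm 1}$ produces the displacement $\pm s_i^jX_i^j(x_0)+O(\sigma_it^{0.99}/\delta)$. Since $1/\delta \leq t^{-0.01}$, we obtain
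\[ |\gamma(p)-x_0| \leq m\varepsilon_j+O(t^{1.97}) \leq t/2 . \]
Repeat the construction with $\gamma(p)$ in place of $p$. The compositions $\gamma_k \in \PP$ converge uniformly on $B_1$ to the required map.

We have $\gamma_k(p) \to x_0$ and $\gamma_k^{-1}(x_0) \to p$, which gives the density. Since $\gamma_k \to \varphi_p$ in the $C^1$ topology near $p$, the map $\varphi_p$ preserves any invariant measurable set up to a null set near $p$. So if one point of $U$ is a density point of that set, all of them are.
\end{proof}

We say that a homeomorphism $h$, defined on the domains and images of the elements of $\PP$, is {\it compatible} with $\PP$ if $h \circ \gamma \circ h^{-1}$ is holomorphic for every $\gamma \in \PP$.

\begin{pro}
\label{pro:hol}
A compatible homeomorphism is holomorphic or antiholomorphic on $U$.
\end{pro}
\begin{proof}
In this proof constants may depend on $h$ and on the frame. If $\varphi$ is admissible then $\varphi'=h \circ \varphi \circ h^{-1}$ is holomorphic on $h(B_1)$, as a locally uniform limit of holomorphic maps.

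{\it Step 1. We have $|\varphi'-\Id| \leq C\|\varphi\|$ on a fixed ball centered at $h(x_0)$, if $\|\varphi\|$ is small.}
We use Bochner's averaging argument. Choose $\rho$ with $B(h(x_0),3\rho) \subset h(B(x_0,\delta/16))$. Choose $\nu<\delta/16$ so that points of $B_1$ at distance at most $\nu$ have images at distance at most $\rho/10$. Let $k=\lfloor \nu/\|\varphi\| \rfloor$. For $l \leq k$ the iterate $(\varphi')^l$ is defined on $B(h(x_0),3\rho)$ and is within $\rho/10$ of $\Id$. The average $A=k^{-1}\sum_{l<k}(\varphi')^l$ satisfies $|DA-\Id| \leq 1/10$ on $B(h(x_0),2\rho)$, and $A \circ \varphi'-A=((\varphi')^k-\Id)/k$. Hence $|\varphi'-\Id| \leq \rho/k$ on $B(h(x_0),\rho)$.

{\it Step 2. A criterion for differentiability.}
Let $F$ be a continuous vector valued map near $x_0$. Suppose that for $p,q$ near $x_0$ and $\|\varphi\|$ small we have
\begin{equation}
\label{equ:F}
\begin{split}
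|F(\varphi p)-F(p)| &\leq C\|\varphi\|, \\
|F(\varphi p)-F(p)-F(\varphi q)+F(q)| &\leq C\|\varphi\|\,(|p-q|+|F(p)-F(q)|).
\end{split}
\end{equation}
We claim that $F(x_0+\xi)=F(x_0)+\Lambda\xi+O(|\xi|^{1.9})$ for an $\R$-linear map $\Lambda$.

We can suppose $x_0=0$ and $F(0)=0$. The first inequality with $\varphi=\varphi_p$ gives $|F(p)| \leq C|p|^{0.99}$. Since $|\varphi_p(q)| \leq 2|p-q|$, the second one then gives $|F(p)-F(q)| \leq C|p-q|^{0.99}$. Let $|\xi|,|\zeta| \leq t$. We have $\varphi_\zeta(\xi+\zeta)=\xi+O(t^{1.99})$. The second inequality for $\varphi_\zeta$, at the points $\xi+\zeta$ and $\zeta$, yields
\[ F(\xi+\zeta)-F(\xi)-F(\zeta)=O(t^{1.9}). \]
As in Hyers' stability theorem, $\Lambda\xi=\lim 2^kF(2^{-k}\xi)$ exists, is additive and continuous, and differs from $F(\xi)$ by $O(|\xi|^{1.9})$.

{\it Step 3. The map $h$ is a $C^1$ diffeomorphism on $U$.}
By step 1 and Cauchy's estimates, $F=h$ satisfies (\ref{equ:F}). So $h$ is differentiable at $x_0$. Near $p \in U$ we have $h=(\varphi_p')^{-1} \circ h \circ \varphi_p$, where $\varphi_p'$ is holomorphic and locally injective, hence locally biholomorphic. Therefore $h$ is differentiable at $p$ and
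\begin{equation}
\label{equ:Dh}
Dh(p)=D\varphi_p'(h(p))^{-1} \circ Dh(x_0) \circ D\varphi_p(p).
\end{equation}
By step 1, $Dh$ is continuous at $x_0$. The same local expression for $h$ makes it continuous at every $p$. Its rank is constant, and it is $2n$ because $h$ is injective.

{\it Step 4.}
The continuous field $J=(Dh)^{-1} \circ i \circ Dh$ satisfies
\[ J(\varphi p)=D\varphi(p)\,J(p)\,D\varphi(p)^{-1} \]
near $x_0$, and hence it satisfies (\ref{equ:F}). So $J(x_0+\xi)=T+\Lambda\xi+O(|\xi|^{1.9})$. Take $p=x_0$ and $\varphi=g_i^j$ in the invariance relation, and divide by $s_i^j$. We get
\[ \Lambda(X_i^j(x_0))-[DX_i^j(x_0),T]=O(\varepsilon_j^{0.9}+\varepsilon_j\delta_j^{-2}). \]
The least singular value of $\Phi_{X^j}$ at $x_0$ is at least $\delta_j^{C_0} \geq \varepsilon_j^{0.01}$. Letting $j \to \infty$ shows that $T$ is a complex scalar. Since $T^2=-\Id$ we have $T=\pm i$. By (\ref{equ:Dh}), $Dh$ is complex linear on all of $U$, or antilinear on all of $U$.
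\end{proof}

\subsection{Existence of good frames}
A preframe need not move points in all real directions; think of a real group acting at a point of $\R^n$. The points where this happens form a thin set.

\begin{lem}
\label{lem:thin}
Given $K$ there are $C$ and $K'$ with the following property. Let $\eta>0$ be small enough, let $\varepsilon$ be small in terms of $\eta$, and put $\delta=\varepsilon^\eta$, $\tau=\varepsilon^{\sqrt\eta}$. Let $g$ be an $(\varepsilon,\delta,K)$-preframe at $x$. Then at every point of $B(x,\delta^C)$, outside a union of at most $\delta^{-C}\tau^{2-2n}$ balls of radius $\tau$, there is a good $(\varepsilon^{1/2},\tau^C,K')$-frame formed by iterated commutators of the $g_i$ of length at most $C$.
\end{lem}
\begin{proof}
Take $Z_i$, $f$, $f'$ from the quantitative form of lemma \ref{lem:alg}(4). After shrinking the ball to a radius $\delta^C$, both $a_y(X)$ and $|\det(Z_1,\hdots,Z_n)|$ are bounded below on it by a power of $\delta$. Moreover $f$ and $f'$ are two coordinates of a holomorphic chart whose bi-Lipschitz constant is a power of $1/\delta$. Hence the set where $|{\rm Im}\, f| \leq \tau$ and $|{\rm Im}\, f'| \leq \tau$ is covered by the stated number of balls.

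At any other point $y$, the vectors $Z_1,\hdots,Z_n$ together with $Z_{n+1}$ or $Z_{n+2}$ have real Gram determinant at least $\tau^C$. Complete $(X_1,\hdots,X_{m_0},Z_1,\hdots,Z_{n+2})$ to an $m$-tuple by repetitions. It satisfies $a_yc_y \geq \tau^C$. The quantitative form of lemma \ref{lem:alg}(2), with $Y=Z_1$, gives monomials $P_i$ in $X$ of bounded length with $\Delta_y(P(X)) \geq \tau^C$. By lemma \ref{lem:word}, the maps $\hat P_i(g)$ form a frame with sizes $\tau^{-C}\pi(P_i)$ and the stated parameters. It is good if $2C\sqrt\eta \leq \eta_{K'}$ and $\varepsilon$ is small.
\end{proof}

The hypotheses on $G$ enter only through the next proposition.

\begin{pro}
\label{pro:start}
Let $G$ be as in theorem \ref{teo:rigid}. There is $K$ such that for every $\eta>0$ there is a finite set $\Sigma \subset G$ with the following property. For every small $V$ there are arbitrarily small $\varepsilon$, a radius $\varepsilon^\eta \leq r \leq 1/12$, and an $(\varepsilon,\varepsilon^\eta,K)$-preframe $g$ at a point of $B(0,r/2)$, such that $g_i \in \PP(\Sigma,V)$ and $|g_i-\Id| \leq \varepsilon$ on $B(0,6r)$.
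\end{pro}
\begin{proof}
{\it Suppose first that $\Gamma=\ker j^1$ is not trivial.} Let ${\mathfrak q}$ be the rational Lie algebra generated by $\log \Gamma$. By lemma \ref{lem:normal}, applied to its complex span, there is $X \in {\mathfrak q}^m$ with $w(X) \neq 0$, and ${\mathfrak q}$ is not nilpotent. Fix $X$, and take $Y \in {\mathfrak q} \setminus \{0\}$ of a very large order $d$.

Let $Z$ be a monomial in the finite list for lemma \ref{lem:alg}(1), and let $k$ be its degree in $Y$. The order of $Z(X,Y)$ is at least $k(d-1)+1$. By (\ref{equ:malcev}) there are $\gamma_Z \in \Gamma$ and a common integer $q>0$ such that
\[ \gamma_Z=\Id+qZ(X,Y)+O(|z|^{2k(d-1)+1}). \]
Let $\Sigma$ be the set of the $\gamma_Z$. The formula remains true when we replace $X$ and $Y$ with their Taylor polynomials of degree $2K_1d$, and we do so. Put $Y_r=Y/r^d$. As $r \to 0$ we have on $B(0,6r)$
\[ \gamma_Z=\Id+qr^{kd}\big(Z(X,Y_r)+O(r^{d-1})\big), \qquad Z(X,Y_r)=O(r^{1-K_1}). \]

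Let $y=ry_0$, where $|y_0|<1/2$ and the leading terms of $w(X)$ and $Y$ do not vanish at $y_0$. For small $r$, the fields $X_i$ and $Y_r$ are bounded by $1/r$ on $B(y,r)$, and $a_y(X)|Y_r(y)|^2 \geq r^C$. Here and below $C$ does not depend on $Y$. The quantitative form of lemma \ref{lem:alg}(1) gives $Z_1,\hdots,Z_m$ in the list with $a_y(Z(X,Y_r)) \geq r^C$. If $d$ is large and $r$ is small, the $\gamma_{Z_i}$ form an $(r^{d/2},r^C,2K_1)$-preframe at $y$, with sizes $qr^{k_id-K_1}$. It suffices to take $d \geq 2C/\eta$.

{\it Suppose now that $j^1$ is injective.} The identity component $H$ of the closure of $j^1G$ is not trivial. Its preimage $G^0$ is an infinite normal subgroup of $G$, and $j^1G^0$ is dense in $H$. By lemma \ref{lem:normal} the algebra ${\mathfrak g}(G^0)$ is not solvable. So neither $G^0$ nor $H$ is solvable. Let $Q$ be the quotient of $H$ by its radical, and let $(e_l)$ be a basis of its semisimple Lie algebra.

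Fix a small $\nu>0$. Call a tuple $(f_l)$ in $G^0$ $t$-adapted if its image in $Q$ is $(\exp (te_l'))$ with $|e_l'-e_l| \leq \nu$. Each $e_l$ is a combination of the brackets $[e_i',e_k']$ with bounded real coefficients. Approximate them by fractions $n_{ik}^l/q$, for a fixed large $q$. For small $t$, the products $\prod [f_i,f_k]^{n_{ik}^l}$ form a $qt^2$-adapted tuple.

By density there is a $t$-adapted tuple whose linear parts are within $Ct$ of $\Id$. After conjugation by any sufficiently strong homothety, its elements are within $2Ct$ of $\Id$ on the unit ball. Iterate the previous construction, using the ball of radius $1/2+2^{-j-1}$ at step $j$. By lemma \ref{lem:word} the distances to $\Id$ satisfy $\sigma_{j+1} \leq C^{j+1}\sigma_j^2$. Hence $\sigma_j \leq \beta_j:=(Ct)^{2^j}$, with $C$ independent of $t$. Projection to $Q$ shows that the linear parts at step $j$ are at distance at least $t^{2^j}/C$ from $\Id$. Therefore, given $\alpha>0$, we can fix $t$ and the initial tuple so that we obtain maps
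\[ \psi_j=\Id+\beta_jY_j, \qquad |Y_j| \leq 1, \quad Y_j(0)=0, \quad |DY_j(0)| \geq \beta_j^\alpha \]
for all large $j$, on a small ball that does not depend on $j$.

If $Y$ is any formal field with $Y(0)=0$ and $DY(0) \neq 0$, lemma \ref{lem:normal} applies to the algebra generated by the $\gamma_*Y$, $\gamma \in G$. So some Taylor coefficient of some $w(Z)$ is non-zero, where the $Z_i$ are monomials in these fields. Apply the complex case of lemma \ref{lem:loj} to each entry of $DY(0)$. We obtain a finite set $\Sigma_0 \subset G$, a finite list of such coefficients and an exponent $e$, all depending only on $G$, such that for $Y=Y_j$ one of the coefficients has modulus at least $\beta_j^{e\alpha}$.

Let $\Sigma$ consist of $\Sigma_0$ and the initial tuple. Given $V$, fix a small $r$. By Cauchy's estimates, $|w(Z)| \geq \beta_j^{2e\alpha}$ at some point of $B(0,r/2)$ when $j$ is large. We have $\gamma\psi_j\gamma^{-1}=\Id+\beta_j(\gamma_*Y_j+O(\beta_j))$ for $\gamma \in \Sigma_0$. By lemma \ref{lem:word}, the words $\hat Z_i$ in these maps form a preframe with $\varepsilon=\beta_j^{1/2}$ and $\delta=\beta_j^{5e\alpha}$. Its constant $K$ is twice the maximal length of the monomials. It suffices to take $10e\alpha \leq \eta$.
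\end{proof}

\subsection{The exceptional set}
\begin{pro}
\label{pro:global}
Let $G$ be as in theorem \ref{teo:rigid}. There is a finite set $\Sigma \subset G$ such that for every small $V$ there is a ball $B=B(0,r)$ with the following property. The set $E$ of points of $B$ that lie in no homogeneous ball of $\PP(\Sigma,V)$ satisfies ${\mathcal H}^{2n-1}(E)=0$.
\end{pro}
\begin{proof}
Apply proposition \ref{pro:start} with $\eta$ small, and then lemma \ref{lem:thin}. The excluded balls have total volume at most $C\delta^{-C}\tau^2$, so they do not cover $B(x,\delta^C)$. We obtain a good frame $g^0$ at a point of $B(0,3r/4)$. By lemma \ref{lem:word} its elements are within $\varepsilon^{1/2}$ of $\Id$ on $B(0,3r)$. Let $g^j$ and $x_0 \in B$ be given by proposition \ref{pro:tower}.

Divide the weights of that proposition by $K'$. Then $|g_i^0-\Id| \leq e^{-d_i^0}$ on $B(0,3r)$, and $d_0 \geq \log(1/r)/(2K'\eta)$. If $\eta$ was chosen small enough, lemma \ref{lem:tower} applies with center $0$, $\rho=r$ and $\theta=1/2$. The functions $u_j \leq -1/2$ are decreasing up to summable constants. They converge on $B$ to a function $u$ that is plurisubharmonic or identically $-\infty$.

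By proposition \ref{pro:tower}, the numbers $d_i^j$, $d_i^{j+1}$ and $\log(1/\varepsilon_j)$ are all comparable with $d_j$, uniformly in $j$. By (\ref{equ:span}), some $g_i^j$ moves $x_0$ by at least $\delta_j^{C_0}\varepsilon_j^{K'}$. Hence $u(x_0)>-\infty$, and the set $\{u=-\infty\}$ is polar.

Put $f_j=\hat w(g^j)$ and $D_j=d_1^j+\hdots+d_{m_0}^j$. The functions $v_j=D_j^{-1}\log|f_j-\Id|$ are plurisubharmonic and uniformly bounded above. Let $\tilde v_j(x)$ be the supremum of $v_j$ on $B(x,3 \cdot 2^{-j-2}r)$. Each $g_i^{j+1}$ is an iterated commutator of $f_j$ and elements of $g^j$, in which $f_j$ occurs. Apply lemma \ref{lem:word} with $f_j$ as a letter, on balls of radius $2^{-j-2}r$. We get
\[ u_{j+1}(x) \leq (1-\lambda)u_j(x)+\lambda \tilde v_j(x)+o(1). \]
Here $\lambda$ is the share of the occurrences of $f_j$ in the weight of a word that realizes $u_{j+1}(x)$. It is bounded below by a positive constant. Therefore $\liminf \tilde v_j(x) \geq u(x)$ whenever $u(x)>-\infty$.

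It follows that, for every $k$, the upper semicontinuous regularization of $\sup_{j \geq k}v_j$ is at least $u$. By H. Cartan's theorem, the regularization coincides with the supremum outside a polar set \cite[section 5.7]{AG}. So there is a polar set $E_0$ such that
\[ \limsup_{j \to \infty} v_j(x) \geq u(x)>-\infty \qquad \forall x \in B \setminus E_0 . \]
Polar subsets of $\R^{2n}$ have vanishing ${\mathcal H}^{2n-1}$ measure \cite[section 5.9]{AG}.

Fix $x \in B \setminus E_0$. Write $g_i^j=\Id+s_iX_i$ with $s_i=\exp(u_j(x)d_i^j)$, and put $\omega_j=e^{-d_j/2}$. Then $|X_i| \leq 1$ on $B(x,2^{-j}r)$, and $\omega_j^k \leq s_i \leq \omega_j$ for an integer $k$ that depends only on $x$. By lemma \ref{lem:word},
\[ |w(X)(x)| \geq \exp\big((v_j(x)-u_j(x))D_j\big)-\omega_j(2^j/r)^C . \]
Recall that $d_j \geq 2^jd_0$. We conclude that, for every $\eta'>0$, the tuple $g^j$ is an $(\omega_j,\omega_j^{\eta'},k)$-preframe at $x$ for infinitely many $j$.

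For each $k$ fix a small $\eta'$ allowed by lemma \ref{lem:thin}. Let $E_{j,k}$ be the set of points of $E$ where $g^j$ is an $(\omega_j,\omega_j^{\eta'},k)$-preframe. For large $j$, apply lemma \ref{lem:thin} at the points of a maximal $\omega_j^{C\eta'}$-separated subset of $E_{j,k}$. No point of $E$ carries a good frame. So $E_{j,k}$ is covered by balls whose radii, raised to the power $2n-1$, have sum at most $\omega_j^{\sqrt{\eta'}-C\eta'}$. The exponent is positive for small $\eta'$, and so these bounds are summable in $j$. Hence ${\mathcal H}^{2n-1}(\limsup_j E_{j,k})=0$. Finally $E \subset E_0 \cup \bigcup_k \limsup_j E_{j,k}$.
\end{proof}

A closed subset of a ball of $\C^n$ with vanishing ${\mathcal H}^{2n-1}$ measure has connected complement, and it is removable for bounded holomorphic functions; see \cite[appendix]{Chirka}.

\begin{proof}[proof of theorem \ref{teo:dense}]
Take $\Sigma$, $B$ and $E$ from proposition \ref{pro:global}. The set $E$ is closed in $B$. Its complement is connected, has full measure and is covered by homogeneous balls. By proposition \ref{pro:trans} and connectedness, all points of $B \setminus E$ have the same orbit closure. This closure contains $B \setminus E$, which gives (a). In the same way, an invariant measurable set is null in all these balls or has full measure in all of them, which gives (b).
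\end{proof}

\begin{proof}[proof of theorem \ref{teo:rigid}]
Let $hGh^{-1} \subset \diff{n}$ and take $\Sigma$ from proposition \ref{pro:global}. If $V$ is small then $h$ is compatible with $\PP(\Sigma,V)$. By proposition \ref{pro:hol}, $h$ is holomorphic or antiholomorphic near each point of $B \setminus E$. An injective map cannot be both on an open set, and $B \setminus E$ is connected. So $h$ or $\overline h$ is holomorphic on $B \setminus E$. Since $h$ is continuous and $E$ is removable, the same holds on $B$.
\end{proof}

\subsection{Generic pairs}
\begin{proof}[proof of corollary \ref{cor:generic}]
Let $(f,g) \in {\mathcal D}^2$ and put $X=\log f$, $Y=\log g$. The hypotheses of the theorems hold for $\langle f,g \rangle$ if
\begin{equation}
\label{equ:cert}
w\big((\ad X)^{l}Y,(\ad X)^{2l}Y,\hdots,(\ad X)^{m_0l}Y\big) \neq 0
\end{equation}
for some $l$. Each Taylor coefficient of this field is a polynomial in a finite jet of $(f,g)$. Let $S$ be $W_n$, $S_n$ or $H_n$, according to ${\mathcal D}$. It suffices to satisfy (\ref{equ:cert}), for a fixed $l$, with polynomial fields $X,Y \in S$ having prescribed finite jets at $0$.

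The elements of $S$ are described by arbitrary potentials: components, $(n-2)$-forms or Hamiltonians. Choose $A_i \in S$ with polynomial potentials $F_i$ and $w(A)(0) \neq 0$. Let $l$ be large and let $I$ denote integration in $z_1$ from $0$. The potential $F=\sum_i I^{il}F_i$ satisfies $\partial^{il}F/\partial z_1^{il}=F_i+O(|z|^l)$. Thus, for $X=\partial/\partial z_1$ and the field $Y$ with potential $F$, the left side of (\ref{equ:cert}) does not vanish at $0$. Translate this pair to a point $y \neq 0$. By interpolation there are polynomial potentials with the same high order jets at $y$ and with the prescribed jets at $0$. For them the left side of (\ref{equ:cert}) is a non-zero polynomial vector field.
\end{proof}

\subsection{Example}
Let $G$ be generated by $(x+y^2,y)$ and $(x,y+x^2)$. The infinitesimal generators have Hamiltonians proportional to $y^3$ and $x^3$. We have
\[ \{x^3,x^ay^b\}=3b\,x^{a+2}y^{b-1}, \qquad \{x^2y^2,x^ay^b\}=2(b-a)\,x^{a+1}y^{b+1}. \]
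So ${\mathfrak g}(G)$ contains the fields with Hamiltonians $x^2y^2$ and $x^{3+k+2l}y^{k-l}$ for $0 \leq l \leq k$. These pairs of exponents are Zariski dense in the plane. If $D$ is a non-zero linear differential operator with coefficients in ${\mathbb K}$, then $x^{-a}y^{-b}D(x^ay^b)$ is a non-zero polynomial in $(a,b)$. Hence no such operator kills all these Hamiltonians, and their jets at the generic point span all jets. Thus ${\mathfrak g}(G)\gen$ contains $H_2$ and is large.

By theorems \ref{teo:rigid} and \ref{teo:dense}, the group $G$ is topologically rigid and acts ergodically near the origin, where almost all its orbits are dense. All its elements have Jacobian $1$, so none of them has an attracting fixed point.

\end{document}
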